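\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\MM}{\mathcal M}
\newcommand{\BM}{\overline{\mathcal M}}
\newcommand{\BH}{\overline{\mathcal H}}
\newcommand{\OO}{\mathcal O}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tj}{\tilde{\jmath}}

\begin{document}

\title[Sweeping slopes of the gonality loci]{Sweeping slopes of the gonality loci in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The sweeping slope of the $d$-gonal locus is the supremum of the ratio $\delta/\lambda$ over curves that cover the locus. Its known values, all for $d\le 5$, tend to $5+6/d$ as the genus grows. We show that $5+6/d$ is an asymptotic upper bound in every degree, and that it is not the limit when $d$ is large. In that case the sweeping slope is less than $5$ in every sufficiently large genus. The proof combines Bogomolov inequalities for representations of the symmetric group with a recursion for volumes of divisors on Hurwitz spaces.
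\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\BM^1_{g,d}\subset\BM_g$ be the closure of the locus of complex curves that admit a map of degree $d$ to $\bbP^1$. The slope of a complete curve $B\subset\BM_g$ is $(\delta\cdot B)/(\lambda\cdot B)$, where $\delta$ is the total boundary class and $\lambda$ is the Hodge class. We call $B$ sweeping if it is a general member of a family of irreducible curves covering a dense subset of $\BM^1_{g,d}$. The sweeping slope $s(d,g)$ is the supremum of the slopes of sweeping curves.

The problem of finding $s(d,g)$ goes back to Stankova-Frenkel \cite[Section 13]{SF}, see also \cite[Section 1]{DP1} and \cite{P}. It has been solved only for $d\le 5$. Cornalba--Harris \cite{CH} proved that $s(2,g)=8+4/g$. By \cite{SF, BS, DP1} we have $s(3,g)=7+6/g$ for even $g$ and $s(3,g)=7+20/(3g+1)$ for odd $g$. Patel \cite{P} proved that
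$$ s(4,g)=\frac{13}{2}+\frac{15}{2g} \qquad\text{and}\qquad s(5,g)=\frac{31}{5}+\frac{44}{5g} $$
for $g\equiv 3 \pmod 6$ and $g\equiv 16\pmod{20}$, respectively. All of these values have the form $5+6/d+O(1/g)$. In this paper we decide whether this formula holds in every degree.

Our first result shows that it always holds as an upper bound.

\begin{theorem}
\label{thm:upper}
For every $d\ge 4$ there is a constant $C_d$ such that, for all sufficiently large $g$,
$$ s(d,g)\le 5+\frac{6}{d}+\frac{C_d}{g}. $$
\end{theorem}

Our main result shows that it fails as an equality.

\begin{theorem}
\label{thm:main}
There are absolute constants $c>0$ and $d_0$ such that, for every $d\ge d_0$,
$$ \limsup_{g\to\infty}\, s(d,g)\le 5-c\,\frac{\log d}{d}. $$
In particular, $s(d,g)<5$ for $d\ge d_0$ and all sufficiently large $g$.
\end{theorem}

We remark that the constant $d_0$ given by the proof is effective but very large. We do not determine $s(d,g)$ for any $d\geq 6$, and we do not know whether the left side in Theorem~\ref{thm:main} tends to zero with $d$.

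For $d=4,5$ Patel cancels one boundary divisor between the Bogomolov expressions of the Tschirnhausen bundle and the bundle of quadrics. The classes for the higher syzygy bundles were studied in \cite{DP2}, and Castryck--Vermeulen--Zhao \cite{CVZ} placed all of these among bundles indexed by partitions of $d$. We prove Theorem~\ref{thm:upper} by Patel's cancellation, with the bundle of quadrics replaced by the bundle of the partition $(\lceil d/2\rceil,\lfloor d/2\rfloor)$.

The additional input for Theorem~\ref{thm:main} is Theorem~\ref{thm:volume} below. For instance, it implies that in a sweeping family of covers whose branch points collide only in pairs, the proportion of collisions giving an irreducible nodal curve is $O(1/(d\log d))$. Its proof estimates volumes of divisors. Bakker--Grushevsky \cite{BG} recently used volume estimates, based on Mirzakhani's asymptotics, to show that the slope of $\BM_g$ has order $(\log g)^{-2}$. Their theorem gives no bound for fixed gonality, since the gonality locus may lie in the base locus of their divisors. Our estimate uses instead a recursion in the genus and the growth of Hurwitz numbers.

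\section{Boundary divisors of the Hurwitz space}
\label{sec:boundary}

Fix $d\ge 4$ and put $b=2g+2d-2$. We always assume that $b$ is large in terms of $d$. The letters $c$ and $C$ denote positive absolute constants, while $C_d$ and the constants in $O_d(\cdot)$ depend only on $d$. All of them may change from line to line.

Consider connected, simply branched covers of $\bbP^1$ of degree $d$ with ordered branch points $x_1,\ldots,x_b$ and monodromy transpositions $\tau_1,\ldots,\tau_b$. They form a finite \'etale cover of $\MM_{0,b}$. This cover is connected, because the cube of every elementary braid fixes the Clebsch normal form. Let
$$ q\colon\BH_b\to\BM_{0,b} $$
be the normalization of $\BM_{0,b}$ in it. Then $\BH_b$ is the normalization of the space of admissible covers \cite{HM, ACV}, so it maps onto $\BM^1_{g,d}$. This map is generically finite by the Castelnuovo--Severi inequality. By Abhyankar's lemma $\BH_b$ is locally the quotient of a polydisc by a finite diagonal group, hence it is $\bbQ$-factorial. We omit pullbacks from the notation.

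\subsection*{The Hodge class}
Let $\delta_I$ be a boundary divisor of $\BM_{0,b}$, where $j=|I|\le b/2$. We call the component containing the points of $I$ the tail. We write $q^*\delta_I=\sum E$, where each boundary divisor $E$ of $\BH_b$ is \emph{taken with its multiplicity in $q^*\delta_I$}. Let $m_\nu$ be the local degrees over the node of a general cover in $E$. Put $\tj=j(b-j)/(b-1)$. The sum $\psi$ of the cotangent classes of $\BM_{0,b}$ and the Hodge class are
\begin{equation}
\label{eq:lambda}
\psi=\sum_E \tj\, E,\qquad
\lambda=\sum_E\Big(\frac{\tj}{8}-\frac{1}{12}\sum_\nu\Big(m_\nu-\frac{1}{m_\nu}\Big)\Big)E,
\end{equation}
where the second formula is proved in \cite{KKZ, GK}. Note that $\tj\ge \min(j,4d)-O_d(1/b)$, and that $\tj=j-O_d(1/b)$ for $j\le 4d$.

For $j=2$ we define three sums of boundary divisors according to the two colliding transpositions. They are disjoint along $D$, and they share exactly one letter along $T$. Along $\Delta$ they are equal and the other $b-2$ transpositions generate $S_d$. The relevant numbers are as follows, where the last column is correct up to $O(1/b)$.
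$$
\begin{array}{c|ccc}
 & \sum (m_\nu-1/m_\nu) & \text{coefficient in }\delta & \text{coefficient in }\lambda\\ \hline
D & 3 & 0 & 0\\
T & 8/3 & 0 & 1/36\\
\Delta & 0 & 2 & 1/4
\end{array}
$$

\subsection*{Essential divisors}
We call $E$ essential if it is not contracted by the map to $\BM_g$.

\begin{lemma}
\label{lem:essential}
Let $E$ be essential and not contained in $D$, $T$ or $\Delta$. Then exactly one component $X$ over the tail has degree $k\ge 2$. Suppose $X$ has $r$ points over the node, and let $\theta\le r\le k$ be the sum of $1/m_\nu$ over these points. Then
$$ j\ge 3k+r-4,\qquad \sum_\nu\Big(m_\nu-\frac1{m_\nu}\Big)=k-\theta, $$
and the coefficient of $E$ in $\delta$ is at most $\theta$.
\end{lemma}

\begin{proof}
A component of the admissible cover without simple branch points has degree one. A component with $e\geq 1$ simple branch points, marked at its points over the node, depends on at most $\max(e-2,0)$ moduli. The total must be $b-4$. Hence on each side with at least three branch points only one component has degree greater than one.

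Suppose $j=2$. Then the two transpositions are equal and the cover of the other side is disconnected, so one of its two components has degree one. The stable curve is the remaining component without a marked point. It depends on at most $b-5$ moduli, which is a contradiction.

Therefore $j\ge 3$. The pointed curve $X$, of genus $h$ say, must be stable and depend on $j-2$ moduli, so $j-2\le 3h-3+r$. Since $j=2h-2+k+r$, we get $h\ge k-1$ and the first claim. The second claim is clear. Finally, a node of local degree $m$ contributes at most $1/m$ to $\delta$, and the nodes not on $X$ disappear in the stable model.
\end{proof}

We refer to these $E$ as higher divisors. For divisor classes $G_1$ and $G_2$ we write $G_1\preceq G_2$ if, for some $C_d$,
$$ G_2-G_1+\frac{C_d}{b}\,\psi $$
is the sum of a pseudoeffective class and a linear combination of inessential boundary divisors. Thus in comparing boundary expressions we may ignore inessential divisors and errors of size $O_d(\tj/b)$. Let $\psi'$ be obtained from the expression of $\psi$ in \eqref{eq:lambda} by deleting the term $D$.

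\begin{lemma}
\label{lem:easy}
We have $\psi'\preceq 72\lambda$ and $\delta\preceq 4\lambda+\Delta$.
\end{lemma}

\begin{proof}
For $D$, $T$ and $\Delta$ use the table. On a higher divisor $\min(j,4d)\ge k+r$. Hence, up to $O_d(1/b)$, the coefficient of $72\lambda-\psi'$ is $8\tj-6(k-\theta)\ge 0$, and that of $4\lambda-\delta$ is at least
$$ \frac{k+r}{2}-\frac{k-\theta}{3}-\theta\ \ge\ \frac{k-r}{6}\ \ge\ 0. \qedhere $$
\end{proof}

\begin{lemma}
\label{lem:slope}
If $\psi\preceq C_d\lambda$ and $\delta\preceq s\lambda$, then $s(d,g)\le s+O_d(1/g)$.
\end{lemma}

\begin{proof}
For large $b$ the first hypothesis lets us replace the error term in the second one by $O_d(1/b)\lambda$. So for some $s'=s+O_d(1/b)$ the class $s'\lambda-\delta$ is pseudoeffective modulo inessential divisors.

Let $\BH_b\to Z\to\BM_g$ be the Stein factorization, and let $H$ be ample on $Z$. The first map is birational and contracts the inessential divisors, and $H$ pulls back to a big class. Pushing forward, we see that $s'\lambda-\delta+H/n$ is $\bbQ$-effective on $Z$ for every $n\geq 1$. A sweeping curve through a very general point lifts to a curve in $Z$ lying in none of these effective divisors. Hence its slope is at most $s'$.
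\end{proof}

\section{Bogomolov inequalities}
\label{sec:bogomolov}

Let $\rho$ be an irreducible representation of $S_d$ of dimension $n$. For an operator $M$ on $\rho$ write $\langle M\rangle=\tr(M)/n$. Let $\chi_2$, $\chi_3$ and $\chi_{22}$ be the values of $\langle\cdot\rangle$ on a transposition, a $3$-cycle and a product of two disjoint transpositions. Put
$$ u=1-\chi_2^2,\qquad v=\chi_3-\chi_2^2,\qquad w=\chi_{22}-\chi_2^2. $$
If $Z_k$ is the average of the transpositions in $S_k\subset S_d$, then
\begin{equation}
\label{eq:variance}
\big\langle (Z_k-\chi_2)^2\big\rangle=\binom{k}{2}^{-1}\Big(u+2(k-2)v+\binom{k-2}{2}w\Big).
\end{equation}
By Schur's lemma this vanishes for $k=d$. Define
$$ N(D)=2u+2w,\qquad N(T)=\frac{44u+64v}{27},\qquad N(\Delta)=4u. $$
For a higher divisor with $j<4k$ let $N(E)$ be $j^2$ times \eqref{eq:variance}. For all other divisors let $N(E)=0$.

\begin{lemma}
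\label{lem:bogomolov}
We have $\sum_E N(E)E\preceq u\psi$.
\end{lemma}

\begin{proof}
For a bundle $V$ of rank $n$ put $\dis(V)=c_1(V)^2-2n\ch_2(V)$. We use the relative Bogomolov inequality of Moriwaki \cite[Theorem A]{M} in the following form. Let $f$ be a projective morphism with generically smooth one-dimensional fibers onto a smooth quasi-projective variety. If $V$ is semistable on the geometric generic fiber, then $f_*\dis(V)$ is weakly positive, i.e.\ it becomes $\bbQ$-effective after adding any ample $\bbQ$-class.

Choose a finite cover $Y\to\BH_b$ that carries the family $\phi\colon\mathcal C\to\mathcal P$ of Galois closures of our covers, as admissible $S_d$-covers, such that the ramification points are given by sections $R$. Remove a subset of codimension two so that $Y$ is smooth and every fiber of $\mathcal P$ has at most one node. Let $f\colon\mathcal C\to Y$ be the projection. We construct $V$ by modifying the trivial bundle $\rho\otimes\OO_{\mathcal C}$.

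\smallskip
\emph{The generic fiber.} For a general cover consider $U=(\phi_*\OO\otimes\rho)^{S_d}$ on $\bbP^1$. At a ramification point $R$ with inertia $\tau$ and local equation $z$, the subsheaf $\phi^*U\subset\rho\otimes\OO$ is generated by $z^{J_R}\rho$, where $J_R=(1-\tau)/2$.

We claim that consecutive degrees in the splitting of $U$ differ by at most one. This is a case of \cite[Theorem 1.3.4]{LL}, and in genus zero the proof is short. Let the $x_i$ vary, so that $U$ has a flat connection $\nabla$ with logarithmic poles along $x=x_i$. Suppose all degrees of a step $F$ of the generic Harder--Narasimhan filtration exceed those of $U/F$ by at least two. Then the map $F\to (U/F)(x_i)$ induced by $\nabla_{\partial/\partial x_i}$ vanishes. Its polar part is given by the residue of $\nabla$ at $x_i$, so all residues preserve $F$. Hence $\nabla$ induces a regular map $F\to (U/F)\otimes\Omega_{\bbP^1}$, which also vanishes. This contradicts the irreducibility of $\rho$.

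Twist $U$ by a multiple of $x_1$ so that its degrees lie in $[-1,n-2]$. Then $h^1=0$ and $h^0\le n^2$. Fix $R$ over $x_1$ and an eigenbasis of its inertia. As long as $h^0>0$, some section does not vanish at $x_1$. So raising a suitable diagonal entry of $J_R$ by two, and changing the conjugates of $J_R$ accordingly, lowers $h^0$ by one and keeps $h^1=0$. After at most $n^2$ steps we reach $\OO(-1)^n$. From now on we use these modified operators over $x_1$. Their trace-free parts have eigenvalues $O_d(1)$, and the resulting bundle is semistable on the generic fiber of $f$.

\smallskip
\emph{Twisting along the tails.} Let $E$ be a component of $D$, $T$ or $\Delta$, or a higher divisor with $j<4k$. Assume that $1\notin I$. Write the part of $f^*E$ lying over the tail as a sum $\sum\Gamma$ of disjoint components, taken with multiplicities. The stabilizer of $\Gamma$ is generated by the inertia groups along it. It is $S_2\times S_2$ for $D$, $S_3$ for $T$, $S_2$ for $\Delta$, and $S_k$ for a higher divisor. For $i\in I$ let $\bar\tau_i$ be the average of the inertia elements at the points of $\Gamma$ over $x_i$, and put
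$$ M_\Gamma=-\frac14\sum_{i\in I}(\bar\tau_i-\chi_2). $$
This operator has rational eigenvalues and trace zero, and it commutes with the stabilizer of $\Gamma$. Let $V$ be generated locally by $z^{J_R}t^{M_\Gamma}\rho$, where $t$ is a local equation of $\Gamma$. The fractional powers exist on a finite cover of $\mathcal C$. Passing to it preserves generic semistability and multiplies $f_*\dis(V)$ by its degree, so we suppress it.

The bundle $V$ is obtained by twisting local direct summands along divisors. Hence, with $J^\circ$ denoting the trace-free part of $J$,
$$ \dis(V)=-n^2\Big\langle\Big(\sum J_R^\circ\, R+\sum M_\Gamma\,\Gamma\Big)^2\Big\rangle. $$
Summing over the sections $R$ above $x_i$ and over the $\Gamma$ above $E$, we have
$$ f_*\sum R^2=-\frac{d!}{4}\,\psi_i,\qquad f_*\sum R\cdot\Gamma=\frac{d!}{2}\,E\quad (i\in I),\qquad f_*\sum\Gamma^2=-d!\,E. $$
For $i\ne 1$ we have $J_R^\circ=-(\tau-\chi_2)/2$. Therefore $4\langle (J_R^\circ)^2\rangle=u$, and the sum of $\langle M_\Gamma J^\circ_R\rangle$ over $i\in I$ is $2\langle M_\Gamma^2\rangle$. It follows that
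\begin{equation}
\label{eq:dis}
\frac{16}{n^2d!}\,f_*\dis(V)=u\psi+O_d(1)\,\psi_1-\sum_E 16\langle M_\Gamma^2\rangle\,E,
\end{equation}
where the sum runs over the divisors chosen above. By \eqref{eq:variance} and a direct computation for $D$, we have $16\langle M_\Gamma^2\rangle=N(E)$ except along $T$, where it equals $4(u+2v)/3$.

\smallskip
\emph{A further modification along $T$.} Here we may compute on the universal family and pull back. Its total space is smooth along $\Gamma$, and $\Gamma=3\Gamma_0$ for a family $\Gamma_0$ of rational $(-2)$-curves over $T/3$. The restriction of $\rho$ to $S_3$ contains the two-dimensional representation $n(1-\chi_3)/3=n(u-v)/3$ times. Near $\Gamma$ each copy gives a direct summand $V'$ of $V$.

Before twisting along $\Gamma$, the bundle $V'$ has degree $-6$ on such a rational curve. Choose a coordinate $y$ on the curve in which $S_3$ acts dihedrally. The equivariant section $(y,y^{-1})$ then spans a subbundle $\OO(-2)$, with quotient $\OO(-4)$. Replace $V'$ by the kernel of the map to this quotient, twisted by $\Gamma_0/2$ and by the same multiple of $\Gamma$ as before. This preserves $c_1$, and it increases $f_*\ch_2$ by
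$$ \Big(4-\frac{6}{2}-\frac{2}{4}\Big)\frac{T}{3}=\frac{T}{6}. $$
There are $d!/6$ components $\Gamma$. Hence the coefficient of $T$ in \eqref{eq:dis} decreases by $8(u-v)/27$. Note that $4(u+2v)/3+8(u-v)/27=N(T)$.

\smallskip
Now apply Moriwaki's theorem, push forward to $\BH_b$, and average over the permutations of the branch points. We find that
$$ \big(u+O_d(1/b)\big)\psi-\sum_E\Big(1-\frac jb\Big)N(E)E $$
is pseudoeffective. Since $N(E)=O_d(1)$ and $N(E)=0$ for $j\ge 4d$, the lemma follows.
\end{proof}

\subsection*{Two representations}
Put $\zeta=\binom{d-2}{2}w/u$. The vanishing of \eqref{eq:variance} for $k=d$ gives
$$ \frac vu=-\frac{1+\zeta}{2(d-2)}. $$
The standard representation has $w=-4/(d-1)^2$, so $\zeta<0$.

Next take the partition $(\lceil d/2\rceil,\lfloor d/2\rfloor)$. The content formula gives $\chi_2=(d-4)/(2d-2)$ for even $d$ and $\chi_2=(d-3)/(2d)$ for odd $d$. As the partition has two rows, its restriction to $S_3$ contains no sign representation, so $1-3\chi_2+2\chi_3=0$. Hence
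$$ \zeta=\frac{(d-3)-(2d-3)\chi_2}{1+\chi_2}, $$
which equals $1$ for even $d$ and $(d-3)/(d-1)\ge 1/2$ for odd $d$.

Lemma~\ref{lem:bogomolov} is linear in $(u,v,w)$. Taking positive combinations of these two cases, we conclude that
\begin{equation}
\label{eq:Bzeta}
0\preceq B_\zeta:=\psi-\sum_E N_\zeta(E)E\qquad\text{for }0\le\zeta\le 1/2,
\end{equation}
where $N_\zeta$ is $N$ evaluated at $u=1$, $v=-(1+\zeta)/(2d-4)$ and $w=\zeta/\binom{d-2}{2}$.

\begin{lemma}
\label{lem:compare}
Let $s_d=5+6/d$ and $\mu=8d/(3d-6)$. For $0\le \zeta\le 1/2$ we have
$$ 0\preceq \mu(s_d\lambda-\delta)-2\zeta\binom{d-2}{2}^{-1}D+\frac{576\,\zeta}{d-2}\,\lambda. $$
\end{lemma}

\begin{proof}
We first show that $B_0\preceq\mu(s_d\lambda-\delta)$. Let $\delta_E$ be the coefficient of $E$ in $\delta$. By \eqref{eq:lambda}, the coefficient of $E$ in $3(d-2)\big(\mu(s_d\lambda-\delta)-B_0\big)$ is
\begin{equation}
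\label{eq:coefficient}
(2d+12)\tj+3(d-2)N_0(E)-\Big(\frac{10d}{3}+4\Big)\sum_\nu\Big(m_\nu-\frac1{m_\nu}\Big)-8d\,\delta_E.
\end{equation}
We have $N_0(D)=2$, $N_0(\Delta)=4$ and $27N_0(T)=44-32/(d-2)$. Using the table, we see that \eqref{eq:coefficient} vanishes in these three cases up to $O_d(1/b)$.

On a higher divisor, Lemma~\ref{lem:essential} bounds the two subtracted terms by
$$ \Big(\frac{10d}{3}+4\Big)k+\Big(\frac{14d}{3}-4\Big)r\le 8dk. $$
If $j\ge 4k$, then the first term of \eqref{eq:coefficient} is larger than this. If $j<4k$, then $j\ge 3(k-1)$ gives
$$ 3(d-2)N_0(E)=\frac{6j^2(d-k)}{k(k-1)}\ge 27(d-k). $$
Together with $j\ge 3k+r-4$, this shows that \eqref{eq:coefficient} is at least
$$ \frac{8d}{3}(k-r)+5k+16r+19d-48-O_d(1/b)>0. $$

Next consider $B_\zeta-B_0=\sum (N_0-N_\zeta)(E)\,E$. Its coefficient is $-2\zeta/\binom{d-2}{2}$ on $D$, zero on $\Delta$, and $32\zeta/(27(d-2))$ on $T$. On a higher divisor it vanishes for $j\geq 4k$, and for $j<4k$ it is at most
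$$ \frac{2\zeta j^2(k-2)}{(d-2)k(k-1)}\le\frac{8\zeta j}{d-2}. $$
Hence
$$ B_\zeta\preceq B_0-2\zeta\binom{d-2}{2}^{-1}D+\frac{8\zeta}{d-2}\,\psi', $$
and we conclude by \eqref{eq:Bzeta} and Lemma~\ref{lem:easy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Lemma~\ref{lem:compare} with $\zeta=1/2$ gives $D\preceq C_d\lambda$. Together with Lemma~\ref{lem:easy} it yields
\begin{equation}
\label{eq:psi-lambda}
\psi\preceq C_d\lambda.
\end{equation}
Lemma~\ref{lem:compare} with $\zeta=0$ gives $\delta\preceq s_d\lambda$. Now apply Lemma~\ref{lem:slope}.
\end{proof}

\section{Volumes and the nodal divisor}
\label{sec:volume}

In this section $G_1\le G_2$ means that $G_2-G_1$ is $\bbQ$-effective. We use the continuity and the log-concavity of the volume of divisors \cite{L}.

\subsection*{A nef class on $\BM_{0,b}$}
Let $\pi\colon\BM_{0,b+1}\to\BM_{0,b}$ be the universal curve, with extra point $x$. Let $\omega$ be its relative dualizing class and $\sigma$ the sum of its sections, so that $\psi_x=\omega+\sigma$. For $a\in\{d-1,d\}$ put
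$$ A_a=a\psi_x-\sum_{1\le|I|<a}(a-|I|)\,\delta_{I\cup x}
 =a\omega+\sigma-\sum_{2\le |I|<a}(a-|I|)\,\delta_{I\cup x}. $$
This is the pullback of $a\omega+\sigma$ from the universal curve over the Hassett space \cite{H} with all weights $1/a$. It is therefore nef \cite[Proposition 2.1]{F}, and $\pi_*(A_a\cdot\delta_{I\cup x})=0$ for $2\le |I|<a$.

Let $B_j$ be the sum of the $\delta_I$ with $|I|=j$. Using $\pi_*\omega^2=-\sum B_j$ and $\pi_*(\omega\cdot\sigma)=-\pi_*\sigma^2=\psi$, we obtain
\begin{align*}
L_b:=\pi_*(A_d^2)&=(2d-1)\psi-\sum_j\gamma(j)B_j,\qquad \gamma(j)=d^2-\max(d-j,0)^2,\\
\pi_*(\omega\cdot A_d)&=\psi-\sum_j\min(j,d)B_j\ \ge\ -O_d(1/b)\,\psi.
\end{align*}
The class $L_b$ is nef and is pulled back from the Hassett space with weights $1/d$. For $j\le d$ its coefficient on $B_j$ is slightly less than $j(j-1)$. Comparing coefficients gives
\begin{equation}
\label{eq:L-bounds}
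\psi/2\le L_b\qquad\text{and}\qquad L_b\preceq 2D+2d\,\psi'.
\end{equation}

Put $Q=\binom d2$ and $\epsilon=1-\binom{d-2}{2}/Q$, so that $1<\epsilon d<4$. The two formulas above imply
\begin{equation}
\label{eq:pairings}
\begin{aligned}
\pi_*(A_{d-1}\cdot A_d)&=L_b-\pi_*(\omega\cdot A_d)\le 2L_b,\\
\pi_*\big((\omega+\epsilon\sigma)\cdot A_d\big)&=\epsilon L_b-(\epsilon d-1)\,\pi_*(\omega\cdot A_d)\le \tfrac5d\,L_b.
\end{aligned}
\end{equation}

Finally, identify $\delta_{\{b+1,b+2\}}\subset\BM_{0,b+2}$ with $\BM_{0,b+1}$. Its conormal class is $\psi_x$. Since $\gamma(1)=2d-1$ and $\gamma(j+2)-\gamma(j)\ge 4\max(d-1-j,0)$, the restriction of $L_{b+2}$ to it is
\begin{equation}
\label{eq:restriction}
\pi^*L_b+\gamma(2)\psi_x-\sum_{I\neq\emptyset}\big(\gamma(|I|+2)-\gamma(|I|)\big)\delta_{I\cup x}\ \le\ \pi^*L_b+4A_{d-1}.
\end{equation}

Let $\xi_b$ be the supremum of those $t$ for which $L_b-dt\Delta$ is pseudoeffective on $\BH_b$. It is positive because $L_b$ is big.

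\begin{theorem}
\label{thm:volume}
There is an absolute constant $c>0$ such that $\xi_b\ge c\log d$ for all sufficiently large $d$ and all even $b$ that are sufficiently large in terms of $d$.
\end{theorem}

To prove this we study the normalized volume
$$ f_b(t)=\frac{\vol(\BH_b,\,L_b-dt\Delta)}{(b-3)!\;b!\;Q^b}. $$

\begin{lemma}
\label{lem:size}
We have $5^{-b}\le f_b(0)\le 6^b$.
\end{lemma}

\begin{proof}
The first $b-4d$ monodromy transpositions can be chosen freely. Hence
$$ Q^{b-4d}/d!\le\deg q\le Q^b. $$
On $\BM_{0,b}$ we have
$$ \psi^{b-3}\ge (b-3)!\,\psi_1\cdots\psi_{b-3}=(b-3)!^2. $$
Together with \eqref{eq:L-bounds} this gives the lower bound.

A section of $aL_b$ on $\BM_{0,b}$ is a $\mathrm{PGL}_2$-invariant rational function on $(\bbP^1)^b$, with poles of order at most $2a$ along the diagonals and no other poles. Multiply it by $\prod_{i<j}(x_i-x_j)^{2a}$ and fix three of the points. The result determines the section, and it is a polynomial of degree at most $2a(b-1)$ in each of $b-3$ variables. So $\vol(\BM_{0,b},L_b)\le (b-3)!\,(2b)^{b-3}$, which gives the upper bound.
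\end{proof}

\begin{lemma}
\label{lem:curve}
Let $p\colon W\to Y$ be a surjective morphism of $\bbQ$-factorial projective varieties whose general fiber is an irreducible curve, with $\dim Y\geq 1$. Let $A$ be a nef class of fiber degree $\alpha>0$, and let $G$ be a class of fiber degree at most $\beta$, where $\beta>0$. Then
$$ \vol(W,G)\le\beta\,\dim W\cdot\vol\big(Y,\,p_*(G\cdot A)/\alpha\big). $$
\end{lemma}

\begin{proof}
By continuity and scaling we may assume that $A$ is very ample. Let $S\in|A|$ be general. A nonzero section of $aG$ vanishes along $S$ to order at most $a\beta/\alpha$. Moreover, $h^0(S,aG-iA)\le h^0(S,aG)$ for $i\geq 0$. Hence
$$ \vol(W,G)\le(\beta/\alpha)\dim W\cdot\vol(S,G|_S). $$

The map $S\to Y$ has degree $\alpha$. Pull $G|_S$ back to an equivariant projective model of its Galois closure, and replace it by the average of its conjugates. By log-concavity this does not decrease the volume. The average descends to a birational model of $Y$, and its pushforward to $Y$ is $p_*(G\cdot A)/\alpha$. Pushing forward does not decrease the volume either. Therefore $\vol(S,G|_S)\le\alpha\vol(Y,p_*(G\cdot A)/\alpha)$.
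\end{proof}

\subsection*{The recursion}
Define the increasing function
$$ \varphi_b(t)=\frac{t}{1+9(1+t)/b}. $$

\begin{lemma}
\label{lem:recursion}
We have $\varphi_b(\xi_{b+2})\le\xi_b$. Moreover, for $0\le t\le\xi_{b+2}$,
$$ f_{b+2}(t)\le\frac{4b}{d-1}\int_t^{\xi_{b+2}}(1+y)\,e^{9(1+y)}f_b(\varphi_b(y))\,dy. $$
\end{lemma}

\begin{proof}
Let $W\subset\BH_{b+2}$ be the part of $\Delta$ over $\delta_{\{b+1,b+2\}}$. The map $q$ is generically unramified along $W$. By the local description of $\BH_{b+2}$, the divisor $W$ is normal and $\bbQ$-factorial, it is Cartier, and its conormal class is $\psi_x$. A general point of $W$ consists of a cover in $\BH_b$, a point $x\in\bbP^1$, and an unordered pair of sheets over $x$. So there is a morphism $p\colon W\to\BH_b$, and $W$ is finite of degree $Q$ over the pullback of the universal curve. The general fiber of $p$ is irreducible, because $S_d$ is $2$-transitive.

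We define two divisors on $W$. Let $\Theta$ be the locus where $x$ meets some $x_i$ and $\tau_i$ is disjoint from the chosen pair. Let $\Delta'$ be the part of $p^*\Delta$ lying over the divisors $\delta_{\{i,j\}}$ of $\BM_{0,b+1}$. For $y\geq 0$ put
$$ G_y=\pi^*L_b+4A_{d-1}+dy\,(\psi_x-\Theta-\Delta'). $$

Let $F$ be a section of $aL_{b+2}$ vanishing to order at least $\nu$ along every component of $\Delta$. We claim that its $\nu$-th Taylor coefficient along $W$ gives a section of $aG_{\nu/(ad)}$. By \eqref{eq:restriction} it gives a section of $a(\pi^*L_b+4A_{d-1})+\nu\psi_x$. It vanishes to order at least $\nu$ along $\Delta'$, because other components of $\Delta$ meet $W$ transversally there.

Near a general point of $\Theta$ we pass to the Hassett space with weights $1/d$, from which $L_{b+2}$ is pulled back. There $x_{b+1}-x_i$ and $x_{b+2}-x_i$ are part of a system of coordinates. The three monodromies commute, so the Hurwitz space is \'etale over this chart. Thus $F$ is a holomorphic function divisible by $(x_{b+1}-x_{b+2})^\nu$. On $\BM_{0,b+2}$ the function $x_{b+1}-x_{b+2}$ vanishes along both $\delta_{\{b+1,b+2\}}$ and $\delta_{\{i,b+1,b+2\}}$. Hence the coefficient vanishes to order at least $\nu$ along $\Theta$, and the claim follows.

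Next we intersect $G_y$ with the nef class $A=A_d$, whose degree on the fibers of $p$ is $\alpha=Q(b-2d)$. The divisor $\Theta$ has degree $\binom{d-2}{2}$ over $\sigma$. Also $p_*(\Delta'\cdot A)=\alpha\Delta$, since $A$ is trivial on the tails with two branch points. Using \eqref{eq:pairings} we get
\begin{equation}
\label{eq:push}
\begin{aligned}
\frac{p_*(G_y\cdot A)}{\alpha}&=L_b+\frac{\pi_*\big((4A_{d-1}+dy(\omega+\epsilon\sigma))\cdot A_d\big)}{b-2d}-dy\Delta\\
&\le\Big(1+\frac{9(1+y)}{b}\Big)\big(L_b-d\varphi_b(y)\Delta\big).
\end{aligned}
\end{equation}
The fiber degree of $G_y$ is
$$ Q\big(4(b-2d+2)+dy(\epsilon b-2)\big)\le 4Qb(1+y). $$

Suppose $t<\xi_{b+2}$. Then some multiple $a(L_{b+2}-dt\Delta)$ has a nonzero section. Let $\nu\geq adt$ be its smallest order along a component of $\Delta$, as a section of $aL_{b+2}$. By symmetry we may assume that this component is $W$. Then $G_y$ is effective for $y=\nu/(ad)\ge t$, so the class \eqref{eq:push} is pseudoeffective. Hence $\varphi_b(t)\le\xi_b$, which proves the first assertion.

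For the second assertion, filter the sections of $aL_{b+2}$ by their smallest order $\nu$ along the $\binom{b+2}{2}$ components of $\Delta$. The $\nu$-th graded piece embeds in $\binom{b+2}{2}$ copies of $H^0(W,aG_{\nu/(ad)})$. Summing over $adt\le\nu\le ad\,\xi_{b+2}$ and letting $a\to\infty$, we obtain
$$ \frac{\vol(L_{b+2}-dt\Delta)}{(b-1)!}\le\binom{b+2}{2}\,d\int_t^{\xi_{b+2}}\frac{\vol(W,G_y)}{(b-2)!}\,dy. $$
By Lemma~\ref{lem:curve} and \eqref{eq:push}, the integrand is at most
$$ 4Qb(1+y)\,e^{9(1+y)}\,\frac{\vol(L_b-d\varphi_b(y)\Delta)}{(b-3)!}. $$
Dividing by $(b+2)!\,Q^{b+2}$ gives the desired inequality, since $2d/Q=4/(d-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Suppose $\xi_b\le K$, where $1\le K\le d$. It suffices to show that $d\le e^{CK}$. Put $\ell=\lfloor b/(36K)\rfloor$, so that $\ell\ge b/(72K)$.

The first assertion of Lemma~\ref{lem:recursion} can be rewritten as
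$$ 1+\frac{1}{\xi_b}\le\Big(1+\frac9b\Big)\Big(1+\frac1{\xi_{b+2}}\Big). $$
Hence for $0\le i\le\ell$ we have
$$ 1+\frac1{\xi_{b+2i}}\ge\Big(1+\frac1K\Big)e^{-1/(4K)}\ge 1+\frac1{2K}, $$
i.e.\ $\xi_{b+2i}\le 2K$. For $0\le y\le 2K$ we also have $\varphi_{b+2i}(y)\ge y-\eta$, where $\eta=54K^2/b$.

Now apply the second assertion $\ell$ times, starting from $f_{b+2\ell}(0)$, and bound the last factor by $f_b(0)$. The integration variables $y_1,\ldots,y_\ell$ lie in $[0,2K]$ and satisfy $y_{i+1}\ge y_i-\eta$. As $\ell\eta\le 2K$, the numbers $y_i+(i-1)\eta$ form a nondecreasing sequence in $[0,4K]$. So the domain of integration has measure at most $(4K)^\ell/\ell!\le(4eK/\ell)^\ell$. It follows that
$$ f_{b+2\ell}(0)\le\Big(\frac{8b}{d-1}\cdot 3Ke^{27K}\cdot\frac{4eK}{\ell}\Big)^{\ell}f_b(0)\le\Big(\frac{CK^3e^{27K}}{d}\Big)^{\ell}f_b(0). $$
On the other hand, $b+2\ell\le 2b$, so Lemma~\ref{lem:size} gives
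$$ f_{b+2\ell}(0)/f_b(0)\ge 150^{-b}\ge 150^{-72K\ell}. $$
Therefore $d\le CK^3e^{27K}\,150^{72K}$, and hence $d\le e^{CK}$.
\end{proof}

It remains to combine the two kinds of inequalities.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ be large and put $\xi=c\log d$, with $c$ as in Theorem~\ref{thm:volume}. By that theorem, \eqref{eq:L-bounds} and Lemma~\ref{lem:easy},
$$ d\xi\,\Delta\preceq 2D+144\,d\,\lambda. $$
Substitute this into Lemma~\ref{lem:compare} with $\zeta=1/2$. Since $\binom{d-2}{2}\le d^2/2$, we get
$$ 0\preceq\mu(s_d\lambda-\delta)+\frac Cd\,\lambda-\frac{\xi}{d}\,\Delta. $$
Adding $\xi/d$ times the relation $0\preceq 4\lambda+\Delta-\delta$ of Lemma~\ref{lem:easy} eliminates $\Delta$:
$$ \Big(\mu+\frac\xi d\Big)\delta\preceq\Big(\mu s_d+\frac Cd+\frac{4\xi}{d}\Big)\lambda. $$
By \eqref{eq:psi-lambda} and Lemma~\ref{lem:slope} we conclude that
$$ s(d,g)\le 5-\frac{\xi-6\mu-C}{\mu d+\xi}+O_d(1/g). $$
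Since $\mu\le 16/3$ and $\xi=c\log d$, the subtracted term is at least a constant multiple of $(\log d)/d$ for large $d$.
\end{proof}

\end{document}
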